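\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\cal O}}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\begin{document}

\begin{center}
\large\bf Fibrations on Fano complete intersections\\ of higher index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
We prove that on a very general Fano complete intersection of index $r$ in
$\PP^N$, whose largest degree is at least $12(r+2)+4\lceil\sqrt N\rceil$,
every rational fibration with uniruled fibres has a base of dimension at most
$r-1$, and every rational fibration with fibres not of general type has a base
of dimension at most $r$. Linear projections attain both bounds. No condition
is imposed on the other degrees or on their number, and the proportion of
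families of $n$-dimensional Fano complete intersections covered by the theorem
tends to 1 as $n\to\infty$. For hypersurfaces the first bound was conjectured
by Pukhlikov. The proof applies a form of the Noether--Fano inequality to a
double cover, to which the complete intersection degenerates.

Bibliography: 25 items.
\end{quote}

14E05, 14E08, 14E30, 14J45\vspace{0.3cm}

{\bf 1. Statement of the main result.} We work over $\CC$. Let
$X\subset\PP=\PP^N$, $N=n+k$, be a non-singular complete intersection of
hypersurfaces of degrees $2\leqslant d_1\leqslant\dots\leqslant d_k=d$, such
that
$$
r=N+1-d_1-\dots-d_k\geqslant 1 .
$$
Thus $K_X=-rH$. The symbol $H$ always means the hyperplane class or its pull
back. We call $X$ {\it very general} if it is given by equations whose
coefficients are algebraically independent over $\QQ$.

A {\it fibration} is a dominant rational map $X\dashrightarrow S$ with
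$0<\dim S<n$. Its {\it fibre} is a non-singular projective model of an
irreducible component of a very general fibre. For instance, the fibre of a
general linear projection $X\dashrightarrow\PP^q$ is a linear section with the
canonical class $(q-r)H$. It is a Fano variety for $q\leqslant r-1$ and has
trivial canonical class for $q=r$. The problem is whether another fibration can
do better. Pukhlikov conjectured that a non-singular hypersurface of degree
$d\geqslant[(n+5)/2]$ has no rationally connected fibration with
$\dim S\geqslant r$, see \cite{P16}. We solve the corresponding problem for
almost all families of complete intersections. Set $\nu=\lceil\sqrt N\rceil$.

{\bf Theorem 1.} {\it Assume that $X$ is very general and
\begin{equation}\label{main}
d\geqslant 12(r+2)+4\nu .
\end{equation}
Let $X\dashrightarrow S$ be a fibration.

{\rm (i)} If the fibre is uniruled, then $\dim S\leqslant r-1$.

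{\rm (ii)} If the fibre is not of general type, then $\dim S\leqslant r$.}

{\bf Theorem 2.} {\it Among the multidegrees of all $n$-dimensional Fano
complete intersections, of all codimensions and indices, the proportion of
those satisfying {\rm (\ref{main})} tends to $1$ as $n\to\infty$.}

{\bf Corollary 1.} {\it Let $X$ be as in Theorem 1.

{\rm (i)} The dimensions of the bases of Mori fibre spaces birational to $X$
are exactly $0,1,\dots,r-1$. The least dimension of their fibres is
$\sum(d_i-1)$.

{\rm (ii)} The variety $X$ is not birational to a non-singular Fano complete
intersection of index greater than $r$. In particular, the index is a
birational invariant of the varieties covered by Theorem 1.

{\rm (iii)} Theorem 1 applies to very general hypersurfaces of index
$r\leqslant(N-4\nu-23)/13$.}

{\bf Proof of the corollary.} For $1\leqslant q\leqslant r-1$, the blow up of
$X$ along a general linear section of codimension $q+1$ is a Mori fibre space
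over $\PP^q$. Theorem 1 excludes larger bases. This gives (i), and the same
construction on the second variety gives (ii). For (iii), put $d=N+1-r$ in
(\ref{main}). Q.E.D.

{\bf Proof of Theorem 2.} The numbers $d_i-1$ form a partition of $m=n+1-r$,
and every partition of every $m\in[1,n]$ occurs once. Also $N\leqslant 2n$. Fix
$K>0$. By the Hardy--Ramanujan formula, the proportion of multidegrees with
$r>K\sqrt n$ tends to $\exp(-\pi K/\sqrt6)$. For the others, the right hand
side of (\ref{main}) is $O(\sqrt n)$. By \cite{EL}, the largest part of almost
every partition of $m$ is asymptotic to $\frac{\sqrt{6m}}{2\pi}\log m$, so
almost all of these satisfy (\ref{main}). Now let $K\to\infty$. Q.E.D.

Pukhlikov's conjecture also covers special hypersurfaces and lower degrees, and
predicts the fibrations with $\dim S=r-1$. These parts of it are not proved
here. Sections 2--8 contain the proof of Theorem 1.\vspace{0.3cm}


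{\bf 2. Reduction to a double cover.} Write $d=2e+\varepsilon$ with
$\varepsilon\in\{0,1\}$, and set $b=e+\varepsilon$. By (\ref{main}),
\begin{equation}\label{e}
b\geqslant e\geqslant 6r+12+2\nu .
\end{equation}
Fix forms $g_1,\dots,g_{k-1},g,f$ in $x_0,\dots,x_N$ of degrees
$d_1,\dots,d_{k-1},e,d$, with coefficients algebraically independent over
$\QQ$. Set
$$
U=\{g_1=\dots=g_{k-1}=g=0\}\subset\PP,\qquad D=U\cap\{f=0\}.
$$
Let $D_0=U\cap\{x_0=0\}$ if $\varepsilon=1$, and $D_0=0$ if $\varepsilon=0$.
The variety $U$ is non-singular and $B=D+D_0$ has simple normal crossings. Let
$\sigma\colon V\to U$ be the double cover $z^2=x_0^\varepsilon f$, and $\tau$
its involution. Then
$$
B\sim 2bH,\qquad K_U=-(r+b)H,\qquad K_V=-rH .
$$
The only singularities of $V$ are of transversal type $A_1$, over $D\cap D_0$.
In particular, $V$ is canonical.

The variety $V$ is birational, via $z=x_0^\varepsilon y$, to the fibre over
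$t=0$ of the family
\begin{equation}\label{family}
\{g_1=\dots=g_{k-1}=0,\ g=ty,\ x_0^\varepsilon y^2=f\}
\subset\PP(1^{N+1},e)\times{\mathbb A}^1 .
\end{equation}
The two are isomorphic where $x_0\neq0$. The affine cone over this fibre is a
complete intersection, non-singular outside the $y$-axis. By Grothendieck's
theorem \cite[XI, 3.14]{SGA}, a complete intersection that is non-singular in
codimension 3 is locally factorial, so the graded ring of the cone is
factorial. Hence $V\setminus\{x_0=0\}$ has trivial class group, and
$\mathop{\rm Cl}V$ is generated by the prime divisor $\{x_0=0\}$. In
particular, {\it $\tau$ acts trivially on $\mathop{\rm Cl}V$}.

{\bf Theorem 3.} {\it Let $1\leqslant q\leqslant r+1$ and let $G$ be the fibre
of a fibration $\varphi\colon V\dashrightarrow\PP^q$, chosen to admit a morphism
to $V$. Then $K_G+(r-q)H$ is pseudoeffective.}

{\bf Theorem 3 implies Theorem 1.} We use the following fact. Let a normal
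variety be mapped onto a non-singular curve by a projective morphism with
connected fibres. If a very general fibre is uniruled, or is not of general
type, then the same holds for every component of every fibre. See
\cite[IV.1.8]{K96} and \cite[Theorem 1.2]{Ta}, respectively.

Suppose that (i) or (ii) fails, and put $q=r$ or $q=r+1$, respectively.
Composing with a dominant map $S\dashrightarrow\PP^q$, we may assume that
$S=\PP^q$. The new fibre is swept out by the old ones, so it is still uniruled,
or still not of general type.

The coefficients of $g_1,\dots,g_{k-1},x_0^\varepsilon g^2-t^2f$ are
algebraically independent over $\QQ$. So some isomorphism of fields
$\CC\cong\overline{\CC(t)}$ identifies $X$ with the geometric generic fibre of
(\ref{family}). After a finite base change $C\to{\mathbb A}^1$, the fibration
gives a dominant rational map from the total space to $\PP^q\times C$.

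A fibre over $t=0$ defines a divisorial valuation of the function field of the
total space, with residue field $\CC(V)$. Its restriction to
$\CC(\PP^q\times C)$ is non-trivial, hence divisorial by Abhyankar's inequality.
Therefore, on suitable non-singular models the map is a projective morphism
${\cal X}\to{\cal S}$ that takes a divisor $V'$, birational to $V$, onto a
divisor $S_0\subset{\cal S}$. This morphism is flat over a general point of
$S_0$. Restrict it to a very general curve through a very general point of
$S_0$, and apply the fact above after normalization and Stein factorization. We
see that the fibre $G$ of $V'\to S_0$ is uniruled if $q=r$, and is not of
general type if $q=r+1$.

Compose with a generically finite map $S_0\dashrightarrow\PP^q$. By Theorem 3,
$K_G$ is pseudoeffective in the first case and big in the second. This is a
contradiction. Q.E.D.\vspace{0.3cm}


{\bf 3. A condition of general position.} Call an irreducible rational curve
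$C\subset U$ of degree $\kappa$ {\it special} if the pull back of $f$ to its
normalization is zero, or has at most $\varepsilon\kappa+2$ zeros of odd order.
A binary form of degree $\kappa d$ with this property can be written as
$w_1w_2^2$ with $\deg w_1=\varepsilon\kappa+2$ and $\deg w_2=e\kappa-1$. So such
forms make up a set of dimension at most $\kappa b+2$. Put
$$
j=r+1+\nu .
$$

{\bf Proposition 1.} {\it There is no irreducible subvariety $\Phi\subset U$ of
dimension $>j$ with the following property: for a general linear subspace
$\Lambda\subset\PP$ of codimension $j$, special curves of degree
$\leqslant 2e-2$ contained in $\Phi\cap\Lambda$ cover a dense subset of
$\Phi\cap\Lambda$.}

{\bf Proof.} Suppose that $\Phi$ exists, and let $x\in\Phi$ be a general point.
There is an irreducible family $R$ of special curves through $x$, such that a
general $\Lambda\ni x$ contains a member of $R$. We may assume that all members
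have the same degree $\kappa\leqslant2e-2$ and span subspaces of the same
dimension $\lambda$. Containing a given member imposes $\lambda j$ conditions on
$\Lambda\ni x$. Hence $\dim R\geqslant\lambda j$.

Set $s=[j/\lambda]+1$. Call $s$ curves through a point {\it independent} if
each of them spans a $\lambda$-plane and together they span an $s\lambda$-plane.
A general $\Lambda\ni x$ meets a given subspace of dimension $\leqslant j$
through $x$ only at $x$. Since $(s-1)\lambda\leqslant j$, we can choose $s$
independent members of $R$ one after another. Independence is an open
condition. So independent $s$-tuples of special curves of degree $\kappa$ on
$U$ form a set of dimension at least $s\lambda j$.

We now bound this dimension from above. Rational curves of degree $\kappa$ in
$\PP$ that pass through a given point and span a $\lambda$-plane depend on at
most
\begin{equation}\label{param}
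\lambda(N-\lambda)+(\lambda+1)\kappa-2
\end{equation}
parameters. A general hyperplane section of such a curve consists of $\kappa$
points spanning $\PP^{\lambda-1}$. It imposes at least
$\min(\kappa,\lambda+m-1)$ conditions on forms of degree $m\geqslant1$. With
$u=\kappa-\lambda\geqslant 0$, the Hilbert function $h$ of the curve therefore
satisfies
$$
h(m)-1\geqslant m\lambda,\qquad h(m)-1\geqslant m\kappa-\tfrac12u(u+1).
$$
Once the value of a form at the common point is fixed, its restrictions to
independent curves can be prescribed independently. Use the first estimate for
$g_1,\dots,g_{k-1}$ and the second for $g$ and $f$. The requirement to lie on
$U$ and to be special then imposes on the equations at least
\begin{equation}\label{cond}
\lambda(N+1-r-d)+\kappa e+(\kappa d-\kappa b-2)-u(u+1)
\end{equation}
conditions for each of the $s$ curves. The difference of (\ref{param}) and
(\ref{cond}) is
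$$
\lambda(r+\varepsilon)-u(2e-2-\kappa)\leqslant\lambda(r+1).
$$
The common point adds $N$ parameters. Since our equations are generic over
$\QQ$, we get $s\lambda j\leqslant N+s\lambda(r+1)$, that is,
$s\lambda\nu\leqslant N$. But $s\lambda>j>\nu$, a contradiction.
Q.E.D.\vspace{0.3cm}


{\bf 4. Contraction of bad divisors.} We use the terminology of \cite{KM} and
the following facts. The push forward of a divisor $\Gamma$ to a model $W$ is
written as $\Gamma_W$.

(F1) For a $\QQ$-factorial projective klt pair with a big boundary, the minimal
model program (MMP) with scaling, absolute or relative, terminates. It ends with
a minimal model if the log canonical class is (relatively) pseudoeffective, and
with a Mori fibre space otherwise \cite[1.3.3, 1.4.2]{BCHM}.

(F2) Let $(Y,\Delta)$ be log canonical and $-(K_Y+\Delta)$ relatively ample for
a projective morphism. Then every positive-dimensional irreducible component
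$\Phi$ of a fibre is covered by rational curves $C$ with
$-(K_Y+\Delta)\cdot C\leqslant2\dim\Phi$. See \cite{Ka} and
\cite[Theorem 1.12]{Fu}.

(F3) Let $\Delta\geqslant0$ and let $-(K_Y+\Delta)$ be relatively ample for a
contraction. Then the non-klt locus of $(Y,\Delta)$ has connected intersection
with every fibre \cite[17.4]{K92}.

(F4) If $(Y,\Delta)$ is dlt, the components of $\lfloor\Delta\rfloor$ are
normal, and an intersection of $c$ of them is empty or of pure codimension $c$
\cite[4.16]{K13}. The steps of the $(K_Y+\Delta)$-MMP preserve the dlt property.

Let $Y$ be a non-singular projective variety and $p\colon Y\to U$ a morphism,
birational onto its image, with $p(Y)\not\subset B$. Let $\ell$ be a linear form
not vanishing on $p(Y)$. Call a prime divisor $E\subset Y$ {\it bad} if
$p(E)\subset D$, or if $x_0^\varepsilon f/\ell^{2b}$ is a square in the
completion of $\CC(Y)$ at $E$. This does not depend on $\ell$. When $p(Y)=U$,
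the second condition means that $\ord_E$ has two extensions to $\CC(V)$. Put
$$
a=j+\nu+1=r+2\nu+2 .
$$

{\bf Proposition 2.} {\it Let $\Sigma$ be a reduced divisor on $Y$ containing
the support of $p^*D_0$. Let $\Gamma\geqslant0$ be a $\QQ$-divisor with
$\lfloor\Gamma\rfloor=0$, having no common components with $\Sigma$, such that
$\Sigma+\Gamma$ has simple normal crossing support. Assume that
$$
K_Y+\Sigma+\Gamma+aH
$$
is not pseudoeffective. Then there is a birational contraction
$Y\dashrightarrow W$ over $U$ that contracts all bad components of $\Sigma$,
where $W$ is projective and $\QQ$-factorial and $(W,\Gamma_W)$ is log
canonical.}

{\bf Proof.} Add to $\Gamma$ a small general ample $\QQ$-divisor. The
assumptions still hold, and $\Sigma+\Gamma$ is now $\QQ$-linearly equivalent to
a big klt boundary, so (F1) applies. Let $W$ be the result of the
$(K_Y+\Sigma+\Gamma)$-MMP over $U$. The pair $(W,\Sigma_W+\Gamma_W)$ is dlt, the
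divisor
$$
\Theta=K_W+\Sigma_W+\Gamma_W
$$
is nef over $U$, and $\Theta+aH$ is not pseudoeffective. Suppose that a bad
component $E$ of $\Sigma$ is a divisor on $W$.

{\it Step 1: $(\Theta+aH)|_E$ is nef.} Assume the contrary. By adjunction and
the cone theorem, $E$ has a $(\Theta+aH)$-negative extremal contraction $\chi$.
Since $\Theta$ is nef over $U$, the class $H$ is $\chi$-ample. Let $\Phi$ be a
positive-dimensional component of a fibre of $\chi$. It is finite over $U$.

Choose a general linear form $\ell$, with divisor $H_\ell$ on $W$. Let
$W^\sharp$ be the normalization of $W$ in the field obtained by adjoining
$\sqrt{(x_0/\ell)^\varepsilon}$. Every branch divisor of $W^\sharp\to W$ lies in
$\Sigma_W+H_\ell$. So the pull back of $\Theta+\frac12H_\ell$ is
$K_{W^\sharp}+\Delta^\sharp$, where $\Delta^\sharp\geqslant0$ and the pair is
log canonical \cite[5.20]{KM}. Let $E'$ be the normalization of a component of
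the preimage of $E$. Adjunction gives a log canonical pair $(E',\Delta')$ such
that $K_{E'}+\Delta'$ is the pull back of $\Theta+\frac12H$.

As $E$ is bad, $f/\ell^d$ vanishes on $E'$ or is a square in the completion at
$E'$. In both cases its restriction is a square in $\CC(E')$. Since $E'$ is
normal, $\ell^\varepsilon f$ is the square of a regular section of
$\OO_{E'}(bH)$.

Let $\Phi'\subset E'$ be a component of the preimage of $\Phi$ dominating $\Phi$.
Cut $E'$ by $i=\min(j,\dim\Phi-1)$ general hyperplanes. We get a log canonical
pair whose log canonical class is the pull back of $\Theta+(i+\frac12)H$, and
$a-i-\frac12>\nu$. By (F2), the section of $\Phi'$ is covered by rational curves
$C$ with
$$
\nu\,(H\cdot C)<2(\dim\Phi-i).
$$
This is impossible if $\dim\Phi-i=1$. Hence $i=j<\dim\Phi$, and
$H\cdot C<2N/\nu\leqslant2\nu\leqslant2e-2$.

Suppose that $C\not\subset\{\ell=0\}$, and let $\bar C$ be the normalization of
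its image in $U$. The section $\ell^\varepsilon f$ is a square on $C$. So either
$f$ vanishes on $\bar C$, or the double cover of $\bar C$ defined by
$\ell^\varepsilon f$ is split or rational, and then it has at most two branch
points. Thus the image of $C$ is special. The image of $\Phi$ in $U$ now
contradicts Proposition 1.

{\it Step 2.} By the cone theorem, $\Theta+mH$ is nef for $m\geqslant 2\dim W$.
Run the $(\Theta+aH)$-MMP with scaling of $H$. The push forward of $H$ is
positive on each contracted ray, and the program ends with a Mori fibre space.
We show by induction that $E$ meets no positive-dimensional fibre of any of its
contractions. For the last contraction this is absurd.

Let $W\dashrightarrow W_1$ be the steps already made, an isomorphism near $E$.
Let $\Phi$ be a positive-dimensional fibre of the next contraction, meeting $E$.
By Step 1, the set $E\cap\Phi$ is finite. Take on $W$ a general hyperplane
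section $H_1$ and a general $H_2\sim_\QQ(a-1)H$ with small coefficients. The
boundary $\Sigma+\Gamma+H_1+H_2$ is dlt on $W$, hence on $W_1$. Decrease
slightly the coefficients of $\Sigma-E$. The log canonical class remains
negative on the contracted ray, and the non-klt locus becomes $E\cup H_1$.

The divisor $H_1$ meets $\Phi$, because it is positive on the ray. It misses the
finite set $E\cap\Phi$, because the system of hyperplanes is free near $E$. So
$(E\cup H_1)\cap\Phi$ is disconnected, contrary to (F3). Q.E.D.\vspace{0.3cm}


{\bf 5. The method of maximal singularities.} Call the class of an effective
1-cycle with rational coefficients {\it movable} if it is non-negative on all
effective divisors.

{\bf Lemma 1.} {\it Let $Y\to\PP^q$ be a surjective morphism from a non-singular
projective variety of dimension $>q$, and $M$ the pull back of a hyperplane. A
$\QQ$-divisor $\Xi$ is not pseudoeffective on the components of a very general
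fibre if and only if there is a movable class $\gamma$ with $M\cdot\gamma=0$ and
$\Xi\cdot\gamma<0$.}

{\bf Proof.} If the restriction is not pseudoeffective, it is negative on a
covering family of curves in the fibre \cite{BDPP}. An irreducible curve through
a very general point of $Y$ has a movable class. Conversely, suppose that the
restriction is pseudoeffective. For every ample $\QQ$-divisor $A$, the class
$\Xi+A+tM$ is then big for $t\gg0$. So $\Xi\cdot\gamma\geqslant0$ for all movable
$\gamma$ with $M\cdot\gamma=0$. Q.E.D.

{\bf Proposition 3.} {\it If Theorem 3 fails, there is an irreducible subvariety
$Z\subset U$ of codimension $q$, not contained in $B$, such that:

{\rm (a)} on a resolution $G$ of any component of $\sigma^{-1}(Z)$, the class
$K_G+(r-q)H$ is not pseudoeffective;

{\rm (b)} the pull back of $D$ to the normalization of $Z$ is reduced.}

{\bf Proof.} Let $\varphi=(s_0:\dots:s_q)$, $s_i\in\CC(V)$, be a counterexample.
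The invariant functions $s_i\tau(s_l)+s_l\tau(s_i)$ define a rational map
$\bar\varphi$ from $U$ to the symmetric square of $\PP^q$. Its image has
dimension $\geqslant q$. Let $\psi\colon U\dashrightarrow\PP^q$ be its
composition with a general linear projection.

Choose a resolution $p\colon Y\to U$ of $\bar\varphi$ and $\psi$. Let $\Sigma$
be the sum of all $p$-exceptional prime divisors and the strict transform of
$D_0$. We may assume that $\Sigma+p^{-1}_*D$ has simple normal crossings. Choose
a resolution $\pi\colon\widetilde V\to V$ on which $\varphi$, $\varphi\tau$ and
the natural map $\rho\colon\widetilde V\to Y$ are morphisms. Let $M$, $M'$ and
$\bar M$ be the pull backs of hyperplanes under $\varphi$, $\varphi\tau$ and
$\bar\varphi$. Then $\rho^*\bar M\sim M+M'$.

By Lemma 1, there is a movable class $\gamma$ on $\widetilde V$ with
$M\cdot\gamma=0$, $H\cdot\gamma=1$ and
\begin{equation}\label{NF}
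K_{\widetilde V/V}\cdot\gamma=\sum_E a(E,V)\,(E\cdot\gamma)<q .
\end{equation}
This is the form of the Noether--Fano inequality that we need. Set
$\bar\gamma=\rho_*\gamma$. It is a movable class on $Y$.

{\it Step 1: discrepancies over $U$.} For a prime divisor
$E\subset\widetilde V$ put
$$
A_U(E)=1+\ord_EK_{\widetilde V/U}=1+a(E,V)+\tfrac12\ord_EB .
$$
Let $A=\sum A_U(E)E$, the sum being over those $E$ that are $\pi$-exceptional or
map into $D_0$.

Suppose that such an $E$ does not map into $D_0$. Then $V$ and the ramification
divisor are non-singular at the generic point of its centre, so that
$a(E,V)\geqslant\max(1,\frac12\ord_EB)$ and $A_U(E)\leqslant3a(E,V)$. If $E$ maps
into $D_0$, we use the fact that $(U,B)$ is log canonical. It gives
$\ord_EB\leqslant A_U(E)$, whence
$A_U(E)\leqslant2a(E,V)+2\leqslant2a(E,V)+2\ord_ED_0$. By (\ref{NF}),
\begin{equation}\label{A}
A\cdot\gamma<\alpha,\qquad\mbox{where}\quad\alpha=3q+2 .
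\end{equation}
As $(Y,\Sigma)$ is log canonical, $\rho^*(K_{Y/U}+\Sigma)\leqslant A$. By
(\ref{e}), we have $r+b-a\geqslant6r+10\geqslant2\alpha$. Therefore
\begin{equation}\label{neg}
(K_Y+\Sigma+aH)\cdot\bar\gamma<-(r+b)+\alpha+a\leqslant-\alpha .
\end{equation}

{\it Step 2: $\bar M\cdot\bar\gamma=0$.} Otherwise choose $t>0$ with
$t\bar M\cdot\bar\gamma=\alpha$, and a general $\Gamma\sim_\QQ t\bar M$ with
small coefficients. By (\ref{neg}), Proposition 2 applies and gives a model
$W\to U$. No exceptional divisor of $W\to U$ is bad. Hence on the normalization
$W'$ of $W$ in $\CC(V)$, every prime divisor that is exceptional over $V$ is
$\tau$-invariant.

Let $M_1$ and $M_1'$ be the pull backs of the same general hyperplane under
$\varphi$ and $\varphi\tau$. Then $M_1+M_1'=\rho^*\bar M_1$ for some
$\bar M_1\in|\bar M|$. Since $\tau$ acts trivially on $\mathop{\rm Cl}V$, there
is a function $h$ with
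$$
\Div_Vh=\pi_*M_1-\pi_*M_1' .
$$
The product $h\,\tau(h)$ is constant, so $h$ has order zero along every
$\tau$-invariant divisor. Thus $\Div_{W'}h$ has no components exceptional over
$V$, and is bounded above by the pull back of the $\QQ$-Cartier divisor
$\bar M_{1,W}$. For every $\pi$-exceptional $E\subset\widetilde V$ we obtain
$$
t\ord_Eh\leqslant t\ord_E\bar M_{1,W}\leqslant\ord_E\Gamma_W\leqslant A_U(E).
$$
For the second inequality, note that $\Gamma-t\bar M_1$ is $\QQ$-principal. So
its order along $E$ is the same whether it is computed on $Y$ or on $W$, and on
$Y$ it equals $\ord_E\Gamma\geqslant0$. The third inequality holds because
$(W,\Gamma_W)$ is log canonical and $K_{W/U}\geqslant0$.

On $\widetilde V$ we have $M'-M\sim\sum(\ord_Eh)E$, summed over the
$\pi$-exceptional $E$. Since $M\cdot\gamma=0$, we get
$$
\alpha=t(M'+M)\cdot\gamma=t(M'-M)\cdot\gamma\leqslant A\cdot\gamma,
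$$
which contradicts (\ref{A}).

{\it Step 3.} The map $\psi$ is given by a subsystem of $|\bar M|$. By Step 2,
$\psi^*\OO(1)\cdot\bar\gamma=0$. Let $Y_1$ be a component of a very general
fibre of $\psi\colon Y\to\PP^q$, and $Z=p(Y_1)$. Lemma 1, applied to $\psi\rho$
and $\gamma$, gives (a).

By Lemma 1 and (\ref{neg}), the class $K_{Y_1}+\Sigma|_{Y_1}+aH$ is not
pseudoeffective. Apply Proposition 2 to $Y_1$ with $\Gamma=0$. It shows that
every component of $\Sigma|_{Y_1}$ mapping into $D$ is exceptional over $Z$. All
other components of $(p^*D)|_{Y_1}$ have multiplicity one, since
$(p_*^{-1}D)|_{Y_1}$ is non-singular by generic smoothness. This proves (b).
Q.E.D.

It remains to show that no subvariety $Z$ has both properties (a) and
(b).\vspace{0.3cm}


{\bf 6. The logarithmic normal bundle.} Fix $Z$ as in Proposition 3. From now
on, $p\colon Y\to Z\subset U$ is a resolution such that
$B_Y=(p^*B)_{\rm red}$ has simple normal crossings. Let ${\cal Q}$ be the
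cokernel, modulo torsion, of
\begin{equation}\label{diff}
T_Y(-\log B_Y)\to p^*T_U(-\log B).
\end{equation}
After further blow ups we may assume that ${\cal Q}$ is locally free. Its rank
is $q$. Let $L$ be a divisor in the class $\det{\cal Q}$.

{\bf Proposition 4.} {\it The linear system $|L+qH|$ is free.}

{\bf Proof.} Let ${\cal P}$ be the vector space of all tuples
$(g_1,\dots,g_{k-1},g,f)$, and $({\cal U},{\cal B})$ the universal pair in
$\PP\times{\cal P}$. Put ${\cal T}=T_{\cal U}(-\log{\cal B})|_U$. Our tuple is
generic over $\QQ$. By spreading out and generic smoothness, $(Y,B_Y)\to(U,B)$
extends to a family $({\cal Y},{\cal B_Y})\to({\cal U},{\cal B})$ over an
\'etale neighbourhood of this tuple in ${\cal P}$, with
$({\cal Y},{\cal B_Y})$ log smooth over the base. The bundles
$T_{\cal Y}(-\log{\cal B_Y})|_Y$ and $p^*{\cal T}$ both surject onto
${\cal P}\otimes\OO_Y$, and the kernels are the two bundles in (\ref{diff}).
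Hence ${\cal Q}$ is a quotient of $p^*{\cal T}$. It is enough to show that
${\cal T}(1)$ is globally generated.

The group $GL_{N+1}$ acts on $({\cal U},{\cal B})$ if $\varepsilon=0$, and the
stabilizer of $\{x_0=0\}$ acts if $\varepsilon=1$. The resulting sections of
${\cal T}$ generate its quotient $T_\PP|_U$, or
$T_\PP(-\log\{x_0=0\})|_U$, respectively. The kernel is the logarithmic tangent
bundle along the fibres of the vector bundle ${\cal U}\to\PP$. At a point $x$ it
is spanned by the tuples of forms vanishing at $x$, and by the vector field that
rescales $f$. So it is a sum of $\OO$ and of bundles
$$
{\cal M}_m=\ker\bigl(H^0(\PP,\OO(m))\otimes\OO\to\OO(m)\bigr).
$$
Each ${\cal M}_m$ is a quotient of a sum of copies of ${\cal M}_1$, and
${\cal M}_1(1)=\Omega_\PP(2)$ is globally generated. Q.E.D.

Let ${\cal F}$ be the kernel of $p^*T_U(-\log B)\to{\cal Q}$. The determinant of
$T_Y(-\log B_Y)\to{\cal F}$ vanishes on a divisor $J\geqslant0$. Since
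$K_U+B\sim(b-r)H$, we have
\begin{equation}\label{adj}
K_Y+B_Y\sim(b-r)H+L+J .
\end{equation}
Write $B_Y=B^{\rm odd}+B^{\rm ev}$ according to the parity of the multiplicities
in $p^*B$. Blowing up intersections of components, we may assume that the
components of $B^{\rm odd}$ are disjoint. Let $\Delta$ be the reduced sum of
those components of $p^*D_0$ that do not map into $D$, and put
$P=p^*D_0-\Delta\geqslant0$.

{\bf Lemma 2.} {\it We have $B^{\rm ev}\leqslant J+P$ and
$B_Y+P\leqslant p^*B$.}

{\bf Proof.} The second inequality is clear, as
$B_Y+P=p^*D_0+(p^*D)_{\rm red}$. Let $E$ be a component of $B^{\rm ev}$. If
$p(E)\subset D_0$, then either $E$ is not in $\Delta$, or
$\ord_ED_0\geqslant2$. In both cases $E\leqslant P$.

Otherwise $p(E)\subset D$ and $\ord_ED\geqslant2$. Suppose that $E$ is not a
component of $J$. Then (\ref{diff}) is injective on the fibre at a general point
of $E$. The kernel of $T_Y(-\log B_Y)|_E\to T_E$ at this point is a line. It is
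mapped onto the corresponding line for $D$, by multiplication by $\ord_ED$. So
the quotient map $T_E\to p^*T_D$ is injective, and $E$ is a divisor on the
normalization of $Z$. This contradicts (b). Q.E.D.

Set $c=e+r-3q$. By (\ref{e}), $c\geqslant2q+2$. Consider the divisor
$$
\Xi=K_Y+\Delta+(L+qH)+cH .
$$

{\bf Proposition 5.} {\it The divisor $\Xi$ is not pseudoeffective, and
$\Xi-2(L-qH)$ is linearly equivalent to an effective divisor.}

{\bf Proof.} The normalization of $Y\times_UV$ is non-singular, and its
canonical class is the pull back of $K_Y+\frac12B^{\rm odd}$. By (a), the class
$2K_Y+B^{\rm odd}+2(r-q)H$ is not pseudoeffective. From (\ref{adj}) and
$\Delta+P\sim\varepsilon H$ we get
\begin{align*}
2K_Y+B^{\rm odd}+2(r-q)H&\sim\Xi+(J+P-B^{\rm ev}),\\
\Xi&\sim2(L-qH)+J+(p^*B-B_Y-P).
\end{align*}
Both claims now follow from Lemma 2. Q.E.D.\vspace{0.3cm}


{\bf 7. A vanishing theorem.} If $\varepsilon=1$, let
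$\omega=\dd\log(f/x_0^d)$. This is a global section of $\Omega_U(\log B)$.

{\bf Proposition 6.} {\it Let $T$ be a non-singular projective variety of
dimension $q+1$ with a morphism to $U$, such that $H$ is big on $T$. Let $L_T$
be a divisor with
$$
qH-L_T\equiv\theta H+E,
$$
where $\theta>0$ is rational and $E$ is an effective $\QQ$-divisor. Let $\eta$
be a section of the pull back of $\Omega^q_U(\log B)$, twisted by $L_T$. Then
$\eta=0$ if $\varepsilon=0$, and $\omega\wedge\eta=0$ if $\varepsilon=1$.}

{\bf Proof.} Blowing up $T$, we may assume that $E$ has simple normal crossing
support. Replacing $L_T$ by $L_T+\lfloor E\rfloor$, we may assume that
$\lfloor E\rfloor=0$. The Kawamata--Viehweg theorem gives
\begin{equation}\label{KV}
H^m(T,\OO(L_T-iH))=0\quad\mbox{for }m\leqslant q,\ i\geqslant q .
\end{equation}

Let ${\cal V}$ be the restriction to $U$ of the bundle of homothety invariant
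1-forms on ${\mathbb A}^{N+1}\setminus\{0\}$, with logarithmic poles along
$\{x_0=0\}$ if $\varepsilon=1$. Thus ${\cal V}=\OO(-1)^{N+1}$ for
$\varepsilon=0$, and ${\cal V}=\OO\cdot\frac{\dd x_0}{x_0}\oplus\OO(-1)^N$ for
$\varepsilon=1$. Let $\xi$ be the Euler vector field. The formula
$$
\beta\mapsto\beta-\frac{\langle\beta,\xi\rangle}{d}\,\frac{\dd f}{f}
$$
defines a map ${\cal V}\to\Omega_U(\log B)$. It is onto: the forms killed by
$\xi$ give $\Omega_U(\log D_0)$, and $\dd\ell/\ell$, for a linear form $\ell$, is
sent to $-\frac1d\,\dd\log(f/\ell^d)$.

The kernel has rank $k+1$ and contains $\dd g_1,\dots,\dd g_{k-1},\dd g,\dd f$.
These are linearly independent in every fibre of ${\cal V}$. Indeed, the first
$k$ of them are independent by the non-singularity of $U$ and $D_0$, and are
killed by $\xi$. Outside $D$ the form $\dd f$ is not killed by $\xi$, and on $D$
we use the non-singularity of $D$ and $D\cap D_0$. So the kernel ${\cal R}$ is a
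sum of bundles $\OO(-i)$ with $i\geqslant2$, and we have the Koszul resolution
$$
0\to S^q{\cal R}\to\dots\to{\cal R}\otimes\wedge^{q-1}{\cal V}\to
\wedge^q{\cal V}\to\Omega^q_U(\log B)\to0 .
$$
For $m\geqslant1$ the term $S^m{\cal R}\otimes\wedge^{q-m}{\cal V}$ is a sum of
bundles $\OO(-i)$ with $i\geqslant2m+(q-m-1)\geqslant q$. Pull the resolution
back to $T$ and twist it by $L_T$. By (\ref{KV}), $\eta$ lifts to a section of
$\wedge^q{\cal V}\otimes\OO(L_T)$, and the components of the lift in the summands
$\OO(L_T-qH)$ are zero. For $\varepsilon=0$ there are no other summands. For
$\varepsilon=1$ the lift is divisible by $\dd x_0/x_0$, whose image is
$-\omega/d$. Q.E.D.\vspace{0.3cm}


{\bf 8. End of the proof of Theorem 3.} We keep the notation of Section 6. Take
a small ample $\QQ$-divisor $A'$ on $Y$ such that $\Xi+A'$ is not
pseudoeffective. By Proposition 4,
$$
\Delta+(L+qH)+A'\sim_\QQ\Gamma,
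$$
where $\Gamma$ is effective and big, has simple normal crossing support, and
$\lfloor\Gamma\rfloor=0$. Let $H_1,\dots,H_c$ be general hyperplane sections.
The pair $(Y,\Gamma+\sum H_i)$ is dlt, and its log canonical class is $\Xi+A'$.
By (F1), an MMP for this class leads to a Mori fibre space $W\to W_0$. Let $F$
be its general fibre. The class $H_W$ is big, hence ample on $F$. By (F4), the
set
$$
\Pi=H_{1,W}\cap\dots\cap H_{c,W}
$$
is empty or has codimension $c$. So $\Pi\cap F$ is empty or has codimension at
least $c$ in $F$.

We claim that $\dim F\geqslant q+1$. Otherwise $\Pi\cap F=\emptyset$, so that
$H_W$ is Cartier near $F$. The class $-(K_W+\Gamma_W+cH_W)$ is relatively ample,
and (F2) gives $c<2\dim F\leqslant2q$, which is false.

Let $T_0\subset F$ be a general complete intersection of very ample divisors, of
dimension $q+1$. It passes through a general point of $W$, and it misses $\Pi$
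since $c\geqslant q+2$. Take a common resolution $\mu\colon Y'\to Y$,
$\beta\colon Y'\to W$, and let $T$ be a resolution of the strict transform of
$T_0$ on $Y'$. The classes $H$ and $L+qH$ are nef on $Y$. By the negativity
lemma,
$$
\beta^*H_{i,W}=\mu^*H_i+E_H,\qquad\beta^*(L+qH)_W=\mu^*(L+qH)+E,
$$
where $E_H$ and $E$ are effective and $\beta$-exceptional, and $E_H$ does not
depend on $i$. The support of $E_H$ lies over $\Pi$, so it misses $T$. Thus on
$T$ the class $H$ coincides with $\beta^*H_W$, and is big.

The class $(\Xi+A')_W$ is negative on curves in $F$, and effective divisors are
non-negative on them, because the relative Picard number is 1. By Proposition 5,
$(L-qH)_W\equiv-\theta H_W$ on $F$ for some $\theta>0$. Hence on $T$
$$
qH-L\equiv\theta H+E|_T ,
$$
and Proposition 6 applies.

The surjection $p^*T_U(-\log B)\to{\cal Q}$ defines a nowhere vanishing section
$\eta$ of $p^*\Omega^q_U(\log B)\otimes\OO(L)$. For $\varepsilon=0$, its pull
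back to $T$ contradicts Proposition 6.

Let $\varepsilon=1$. We get $\omega\wedge\eta=0$ at a general point of $Y$. At
such a point $\eta$ spans the top exterior power of the conormal space of $Z$,
so $\omega$ lies in this conormal space. Hence $f/x_0^d$ is constant on $Z$. On
the normalization of $Z$, the pull back of the ample divisor $D$ then equals $d$
times the pull back of $D_0$. This contradicts (b).

Q.E.D. for Theorem 3, and with it for Theorem 1.\vspace{0.3cm}


{\bf 9. Historical remarks.} For $r=1$, the absence of uniruled fibrations
follows from birational superrigidity. Its study began with \cite{IM}; see the
survey \cite{dF} for hypersurfaces and \cite{P01,Zh} for complete intersections.
Fibrations of Kodaira dimension zero on complete intersections of index 1 were
studied in \cite{P12}. For general hypersurfaces of index 2 and large dimension,
Pukhlikov \cite{P16} described all rationally connected fibrations. Within their
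ranges these results say more than Theorem 1, and they hold for Zariski general
or even for all non-singular varieties. Problems on hypersurfaces of higher index
were posed in \cite{P16} and \cite{dF}. We do not know of a proof in the
literature of the bound $\dim S\leqslant r-1$ for a series of complete
intersections of index $r\geqslant3$ and unbounded dimension.

In a different direction, Koll\'ar \cite{K95} used reduction modulo a prime to
exclude rulings and conic bundles on very general hypersurfaces of high degree.
This method was developed in \cite{CCJS}, for fibrations into curves of low
genus, and in \cite{Fi}. Those results cover wider ranges of degrees, and the
fibrations they exclude have one-dimensional fibres. Theorem 1 excludes uniruled
fibres of every dimension below the true minimum $n+1-r$.

Several ingredients of the proof are known. For $\varepsilon=0$, the family
(\ref{family}) is Mori's degeneration \cite{Mo}, which was combined with
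Matsusaka's specialization theorem in \cite{K95}. Proposition 4 is the
variational argument of Ein \cite{Ein} and Voisin \cite{Vo}, in a logarithmic
form as in \cite{PR}. The use of Koszul resolutions to prove the vanishing of
twisted forms on complete intersections, as in Proposition 6, goes back to
\cite{BR}.

\end{document}
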